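\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[authoryear,round]{natbib}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}[section]
\newcommand{\E}{\mathrm{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}

\title{The Limits of Bias Correction for\\ Random Coefficient Panels with Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In linear panels with unit-specific slopes and predetermined regressors, the average slope is generally not identified from a fixed number $T$ of periods. This paper determines how fast the problem disappears as $T$ grows, without a likelihood or a parametric model for the feedback. For a regressor that reverts to its mean at speed $\lambda\in[0,1]$, the worst-case width of the identified set is $T^{-1}\exp(-\Theta(\lambda T))$. A corrected mean group estimator attains this order of bias, up to the constant in the exponent, without knowledge of $\lambda$. For fixed $\lambda>0$, root-$N$ inference therefore needs only slightly more than $\log N$ periods, and the distribution function of the slopes is identified to within order $1/T$, as it is without feedback. Near a unit root, no method improves on a bias of order $1/T$ for the average slope.
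\end{abstract}

\section{Introduction}
Random coefficient panel models let the effect of a regressor differ across firms, households, or countries. The usual target is the average effect. The usual estimator is the mean group (MG) estimator of \citet{PS95}, which averages unit-by-unit least-squares slopes. In many applications the regressors respond to past outcomes. Such feedback biases every unit-level slope, and averaging over $N$ units does not remove the bias.

\citet{Cham22}, in work circulated since 1993, showed that the difficulty is not specific to least squares: with feedback and a fixed number $T$ of periods, the average slope is not identified. \citet{Lee26} extends this result to continuous regressors and derives fixed-$T$ bounds on the mean, variance, and distribution function of the slopes. \citet{TY26} restore identification by means of additional covariates that are independent of the coefficients and errors. The survey of \citet{Bon25} singles out the combination of feedback and slope heterogeneity as an area in need of further work.

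A separate literature lets $T$ grow. With stationary data, the MG estimator has a bias of order $1/T$ and supports inference when $N/T^2\to0$ \citep{HPT99}. Analytical and jackknife corrections remove a fixed number of terms from the bias expansion; see \citet{FL13}, \citet{CP15}, \citet{DJ15}, and \citet{OY19}. The remaining bias is a power of $1/T$. Exponential rates are known in two other settings. \citet{CFHN13} obtain exponentially shrinking bounds with bounded outcomes and discrete, possibly predetermined, regressors. Their argument waits for each regressor value to occur. \citet{BDPW26} obtain an exponentially small bias when the likelihood is known and covariates are not subject to feedback.

To our knowledge, this leaves the quantitative form of Chamberlain's problem open. With continuous regressors and no model for the feedback, how wide is the identified set at a given $T$, and how does the answer depend on persistence?

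\paragraph{This paper} We answer both questions, letting persistence drift with $T$ as in \citet{DJu26}. In their study of panel local projections with common coefficients, a sub-panel carries its own local-to-unity parameter, which is proportional to its length. For this reason the half-panel jackknife fails in the local-to-unity regime. A similar scaling appears in our bounds. If a regressor reverts to its mean at speed $\lambda$, a sub-panel of length $1/\lambda$ has a local-to-unity parameter of order one, whatever the value of $\lambda$. We show that each such sub-panel can be used to remove a fixed fraction of the remaining bias, and that in the worst case it cannot do more. The panel contains about $\lambda T$ of them.

There are three results.

\textit{i)} For any fixed number of regressors, a corrected MG estimator has a bias that is exponentially small in $\lambda T$. For one regressor the bound is $CT^{-1}e^{-\kappa\lambda T}$, uniformly over $\lambda\in[0,1]$.

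\textit{ii)} Two populations can generate the same data while their average slopes differ by $(4T)^{-1}e^{-5\lambda T}$. Together with i), this gives the width of the identified set and the minimax risk for all $(N,T,\lambda)$, up to constants and the constant in the exponent.

\textit{iii)} For fixed $\lambda>0$, a number of slope moments proportional to $T$ is identified up to an exponentially small error. If the slopes have a bounded density, their distribution function is identified to within order $1/T$. This order is sharp, even for strictly exogenous regressors.

Several ingredients are borrowed. The backward recursion in our estimator is a version of the $W$-decorrelation of \citet{DMST18}, who also note that it is a normalized least-mean-squares filter run in reverse time. Exponential stability of such filters under conditional excitation is studied by \citet{Guo94}. The Gaussian pair inside our lower bound is a version of the unit-root identification failure under changing variances discussed by \citet{AA22}. Passing from $T$ moments to a $1/T$ rate for a distribution is familiar from binomial mixtures \citep{TKV17}. What we add is the analysis that is uniform in persistence, the lower bound for every speed of mean reversion, and the construction for high moments under feedback.

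\paragraph{Organization} Section \ref{s:setup} describes the model and the estimator. Section \ref{s:results} states the results, Section \ref{s:take} discusses their practical content and scope, and Section \ref{s:concl} concludes. All proofs are in Appendix \ref{s:proofs}.

\section{The random coefficient setup}\label{s:setup}
\subsection{The setting}
We observe $N$ independent and identically distributed units that satisfy
\begin{equation}\label{e:model}
y_{i,t}=\eta_i+x_{i,t}'\beta_i+u_{i,t},\qquad t=1,\ldots,T,
\end{equation}
where $T\ge2$ and $x_{i,t}\in\mathbb R^K$ may contain lagged outcomes. We usually drop the index $i$, and write $\beta_j$ for the $j$th entry of $\beta$. The main target is $\E[\beta_j]$.

A \emph{structure} is a joint law of the variables in \eqref{e:model}, together with a filtration $(\F_t)$ such that $\eta$, $\beta$, $x_1,\ldots,x_t$, and $u_1,\ldots,u_{t-1}$ are $\F_t$-measurable. The filtration may contain further unobserved characteristics of the unit. Regressors are predetermined, in the sense that $\E[u_t\mid\F_t]=0$. Two structures are \emph{observationally equivalent} if they imply the same law of $(x_t,y_t)_{t\le T}$.

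\subsection{The feedback bias}
Consider a statistic $\sum_tw_ty_t$ in which $w_t$ depends only on $x_1,\ldots,x_t$. Its noise $\sum_tw_tu_t$ has mean zero despite feedback. It would be unbiased for $\beta_j$ if, along every path, the weights summed to zero and $\sum_tw_tx_t$ equaled the $j$th unit vector. In general this cannot be arranged, since the last weight would have to solve $K+1$ equations.

Persistence obstructs even an approximate solution. For $K=1$ and $a_t:=-\sum_{s\le t}w_s$, the two conditions imply $\sum_{t<T}a_t(x_{t+1}-x_t)=1$. If $x_t$ is a martingale and the weights are bounded, the left side has mean zero. Weights of this kind must therefore draw on mean reversion. The lower bound below shows that the same is true of every other method.

\subsection{Bias correction}
Let $A\ge1$ be the constant in Assumptions \ref{a:u}--\ref{a:x} below. Set $n:=\lfloor T/2\rfloor$ and $p:=1/(8A)$, and choose a gain $g\in(0,1]$. The following steps are applied to each unit.

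\emph{Step 1 (first half-panel).} For each $j$, take the shortest closed interval that contains at least $(1-p)n$ of $x_{1,j},\ldots,x_{n,j}$, the leftmost in case of ties. Let $m_j$ be its midpoint and $s_j$ the larger of its half-length and one. Put $m:=(m_1,\ldots,m_K)'$ and $S:=\mathrm{diag}(s_1,\ldots,s_K)$. Let $\widetilde\beta$ be the least-squares slope of $y_t$ on $(1,x_t')$ over $t\le n$, with entries clipped to $[-A,A]$, and let $\widetilde\beta:=0$ if the design is singular. Let $\widetilde\eta:=n^{-1}\sum_{t\le n}(y_t-x_t'\widetilde\beta)$.

\emph{Step 2 (second half-panel).} Put $z_t:=(1,(x_t-m)'S^{-1})'$. Starting from $\vartheta_{T+1}:=(\widetilde\eta+m'\widetilde\beta,\ \widetilde\beta'S)'$, compute
\begin{equation}\label{e:back}
\vartheta_t:=\vartheta_{t+1}+g\,\frac{z_t(y_t-z_t'\vartheta_{t+1})}{|z_t|^2},\qquad t=T,T-1,\ldots,n+1.
\end{equation}
The estimate $\widehat\beta$ is $S^{-1}$ times the last $K$ entries of $\vartheta_{n+1}$.

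The corrected MG estimator is $\widehat\beta_{MG}:=N^{-1}\sum_i\widehat\beta_i$. To see why it works, write $y_t=z_t'\vartheta+u_t$ with $\vartheta:=(\eta+m'\beta,\ \beta'S)'$. Let $e_j\in\mathbb R^{K+1}$ be the unit vector that selects the $j$th slope, and define
\[
P_t:=I-g\frac{z_tz_t'}{|z_t|^2},\qquad r_n:=e_j,\qquad r_t:=P_tr_{t-1},\qquad w_t:=g\frac{z_t'r_{t-1}}{|z_t|^2}.
\]
Since $\vartheta_t-\vartheta=P_t(\vartheta_{t+1}-\vartheta)+gz_tu_t/|z_t|^2$, iteration gives
\begin{equation}\label{e:decomp}
\widehat\beta_j-\beta_j=s_j^{-1}r_T'(\vartheta_{T+1}-\vartheta)+s_j^{-1}\sum_{t=n+1}^Tw_tu_t .
\end{equation}
Because \eqref{e:back} runs backward, $w_t$ involves no regressor after period $t$, and the last sum has mean zero. The bias is the error of Step 1 multiplied by the shrinking vector $r_T$.

\section{Asymptotic results}\label{s:results}
\subsection{Data-generating process}
Fix $A$, $K$, and an integer $L\ge1$. The letters $c$, $C$, and $\kappa$ denote positive constants that depend only on $(A,K,L)$, unless stated otherwise. The speed of mean reversion is $\lambda\in[0,1]$, and
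\[
\tau:=\min(T,1/\lambda),\qquad \varepsilon_\ell:=A^{-1}\min\bigl(1,\sqrt{\ell/\tau}\bigr),
\]
with $\tau=T$ when $\lambda=0$. The scales of the regressors are $D:=\mathrm{diag}(d_1,\ldots,d_K)$, where $1\le d_j\le T$. Both $\lambda$ and $D$ are unknown and may drift with $T$.

\begin{assumption}[Coefficients and errors]\label{a:u}
$\max_j|\beta_j|\le A$, $\E[u_t\mid\F_t]=0$, and $\E[u_t^8\mid\F_t]\le A$.
\end{assumption}

\begin{assumption}[Regressors]\label{a:x}
For some $\F_1$-measurable $\mu$, the process $X_t:=D^{-1}(x_t-\mu)$ satisfies the following whenever $1\le t<t+\ell\le T$.
\begin{enumerate}[i)]
\item $\E|X_1|^8\le A$ and $\E[|X_{t+\ell}|^8\mid\F_t]\le A(1+e^{-\lambda\ell/A}|X_t|^8)$.
\item If $\ell\ge L$, then $\Pr(|v'X_{t+\ell}-a|\ge\varepsilon_\ell\mid\F_t)\ge1/A$ for every $\F_t$-measurable unit vector $v$ and scalar $a$.
\end{enumerate}
\end{assumption}

Part i) of Assumption \ref{a:x} says that the regressors revert to a unit-specific center. Part ii) says that they spread at least like a random walk up to horizon $\tau$. Within these limits, the feedback may be nonlinear, time-varying, and different for every unit. Neither stationarity nor a density is required, and $\eta$ and $\mu$ are unrestricted.

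Let $\cP(\lambda,D)$ be the class of structures that satisfy both assumptions. We write $\cP_\lambda$ for the one-regressor class with $K=L=1$ and $d_1=\sqrt\tau$, which is the scale of an autoregression with root $1-\lambda$.

Lemma \ref{l:ar} verifies Assumption \ref{a:x} for autoregressive regressors with roots anywhere in $[-1,1]$ and innovations that may be correlated with $u_t$. This includes the panel AR(1) model. If $(\lambda,D)$ varies across units, Proposition \ref{p:bias} applies conditionally on $(\lambda,D)$, because the estimator uses neither.

\subsection{Bias bounds}
\begin{proposition}\label{p:bias}
For every structure in $\cP(\lambda,D)$, every $g\in(0,1]$, and every $j$:
\begin{enumerate}[a)]
\item $|\E[\widehat\beta_j-\beta_j]|\le C\,d_j^{-1}T^{-1/2}\exp(-\kappa\min(g,\lambda)T)$.
\item $\E[(\widehat\beta_j-\beta_j)^2]\le C\,d_j^{-2}(g+T^{-1})$.
\end{enumerate}
\end{proposition}

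For fixed $\lambda>0$ and $g=1$, the bias is exponentially small in $T$ and the variance is bounded. In $\cP_\lambda$ we have $(\tau T)^{-1/2}\le T^{-1}\sqrt{1+\lambda T}$. After reducing $\kappa$, part a) with $g=1$ therefore gives
\begin{equation}\label{e:scalar}
|\E[\widehat\beta-\beta]|\le CT^{-1}e^{-\kappa\lambda T}\qquad\text{for all }\lambda\in[0,1].
\end{equation}

\subsection{Limits of bias-correction procedures}
The next result shows that \eqref{e:scalar} cannot be improved, except in its constants. From here on, $A_0$ denotes a sufficiently large absolute constant.

\begin{proposition}\label{p:lower}
Let $A\ge A_0$. For every $T\ge2$ and $\lambda\in[0,1]$, the class $\cP_\lambda$ contains two observationally equivalent structures whose average slopes differ by at least $(4T)^{-1}e^{-5\lambda T}$.
\end{proposition}

In the construction, mean reversion occurs through occasional resets of the regressor. A unit passes through a sub-panel of length $1/\lambda$ without a reset with probability bounded away from zero. Among the units that are never reset, slopes $0$ and $-1/(2T)$ produce identical data.

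Let $W(T,\lambda)$ be the supremum of the difference in average slopes over observationally equivalent pairs in $\cP_\lambda$. This is the worst-case width of the identified set.

\begin{corollary}\label{c:width}
Let $A\ge A_0$. Then
\[
\tfrac14\,T^{-1}e^{-5\lambda T}\le W(T,\lambda)\le C\,T^{-1}e^{-\kappa\lambda T}.
\]
In particular, let $1-\lambda=\exp(-c_0T^{-\gamma})$ for fixed $c_0>0$ and $\gamma\in[0,\infty]$. As $T\to\infty$:
\begin{enumerate}[a)]
\item For $\gamma\in[1,\infty]$: $W(T,\lambda)\asymp T^{-1}$.
\item For $\gamma\in[0,1)$: $-\log W(T,\lambda)\asymp T^{1-\gamma}$.
\end{enumerate}
\end{corollary}

The drifting sequences are those of \citet{DJu26}. In their model, $\gamma=1$ is an isolated regime in which one particular correction fails. In Chamberlain's model it is a boundary for all methods. Below it, the bias can be made smaller than every power of $1/T$. At and above it, the order $1/T$ cannot be reduced.

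\subsection{Estimation risk and asymptotic distribution}
\begin{proposition}\label{p:risk}
Let $A\ge A_0$. For all $N\ge1$, $T\ge2$, and $\lambda\in[0,1]$,
\[
c\Bigl(\frac1{\sqrt N}+\frac{e^{-5\lambda T}}T\Bigr)\le\inf_{\check\beta}\sup_{\cP_\lambda}\bigl(\E[(\check\beta-\E\beta)^2]\bigr)^{1/2}\le C\Bigl(\frac1{\sqrt N}+\frac{e^{-\kappa\lambda T}}T\Bigr),
\]
where the infimum is over all estimators. The upper bound holds for $\widehat\beta_{MG}$ with $g=1$.
\end{proposition}

A vanishing gain makes the correction asymptotically costless. Define $\widehat\sigma_j^2:=N^{-1}\sum_i(\widehat\beta_{i,j}-\widehat\beta_{MG,j})^2$.

\begin{proposition}\label{p:clt}
Let $N,T\to\infty$ along structures in $\cP(\lambda,D)$ with $\mathrm{var}(\beta_j)$ bounded away from zero. Take $g=\min(1,\sqrt{(\log N)/T})$. Suppose that $\lambda T/\log N\to\infty$, or that the structures lie in $\cP_\lambda$ and $N/T^2\to0$. Then
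\[
\sqrt N(\widehat\beta_{MG,j}-\E\beta_j)=\frac1{\sqrt N}\sum_{i=1}^N(\beta_{i,j}-\E\beta_j)+o_P(1),
\qquad
\frac{\sqrt N(\widehat\beta_{MG,j}-\E\beta_j)}{\widehat\sigma_j}\overset{d}{\to}\cN(0,1).
\]
\end{proposition}

The estimator is thus first-order equivalent to the infeasible average of the true slopes.

\subsection{The distribution of the slopes}
We now turn to the other two targets of \citet{Lee26}, the variance and the distribution function. Fix $\lambda\in(0,1]$, and let $\cP^*$ consist of the structures in $\cP(\lambda,I)$ with $|\eta|\le A$ and $|\mu|\le A$. Constants in this subsection may also depend on $\lambda$.

\begin{proposition}\label{p:dist}
Let $F$ and $G$ be the distribution functions of $\beta_j$ under two observationally equivalent structures in $\cP^*$.
\begin{enumerate}[a)]
\item The $k$th moments of $F$ and $G$ differ by at most $Ce^{-\kappa T}$ for all $1\le k\le\kappa T$.
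\item If $G$ has a density bounded by $A$, then $\sup_b|F(b)-G(b)|\le C/T$.
\item For $K=1$ and $A\ge A_0$, there is such a pair with strictly exogenous regressors, both densities bounded by $A$, and $\sup_b|F(b)-G(b)|\ge c/T$.
\end{enumerate}
\end{proposition}

By part a), the identified set for the variance is exponentially narrow. Part b) requires no smoothness of the density, although a single slope can be estimated only to within order $T^{-1/2}$. By part c), feedback does not change the worst-case order for the distribution function.

One could estimate $\beta_j^k$ by multiplying estimates from $k$ separate sub-panels. That gives a bias bound of order $e^{-\kappa T/k}$, which is useless when $k$ is proportional to $T$. The proof instead sums over all ways of splitting the panel, with weights that telescope.

\section{Takeaways for empirical researchers}\label{s:take}
\subsection{Mean reversion determines how large $N$ may be}
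By Proposition \ref{p:risk}, root-$N$ estimation over $\cP_\lambda$ is possible if $N\le T^2e^{2\kappa\lambda T}$, and impossible if $N/(T^2e^{10\lambda T})\to\infty$. For stable regressors, the required panel length is of order $\log N$. For $\gamma\ge1$, it is of order $\sqrt N$.

Some nearly integrated units can be tolerated. Suppose that $K=1$, that the conditions of Lemma \ref{l:ar} hold with common constants given each unit's root, and that the roots have a bounded density on $[-1,1]$. Integrating \eqref{e:scalar} over the roots gives a bias of order $T^{-2}$, without bounding the roots away from one.

\subsection{Standard errors should use the corrected estimates}
By Proposition \ref{p:bias}, the bound on the unit-level variance increases with $g$. The statistic $\widehat\sigma_j^2$ is computed from the corrected estimates, so it reflects any added noise at every $T$. This is the principle behind the bias-correction-adjusted standard errors of \citet{DJu26}. It does not account for the remaining bias.

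\subsection{Scope of the results}
The constants $\kappa$ and $5$ in the exponents do not match. The lower bound is a worst case over $\cP_\lambda$, and a parametric model for the feedback may allow a faster rate. The estimator uses the bound $A$. Our exogeneity condition includes past outcomes in the conditioning set, whereas that of \citet{Lee26} does not. Proposition \ref{p:dist} concerns identification at fixed $\lambda>0$, and makes no claim about optimal estimation of the distribution. We have not studied finite-sample performance by simulation.

\section{Conclusions}\label{s:concl}
The non-identification found by Chamberlain has a size, and this size is governed by the local-to-unity parameter $\lambda T$ of the panel. For the average slope it is $T^{-1}\exp(-\Theta(\lambda T))$, and a backward pass through half of each time series attains it. With stable regressors, feedback is therefore compatible with standard inference in panels of nearly logarithmic length. With nearly integrated regressors, progress beyond order $1/T$ requires further restrictions on the model.

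\appendix
\section{Proofs}\label{s:proofs}
\subsection*{Notation}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_q$ for the $L^q$ norm. Constants may change from line to line. Note that $n\ge T/3$, $T/\tau\ge\lambda T$, and $\sup_t\E|X_t|^8\le C$. A bound $Ce^{-\kappa a}$ on a quantity in $[0,1]$ is trivial for bounded $a$, so in proving it we may assume that $a$ is large.

For every vector $r$,
\begin{equation}\label{e:energy}
|r|^2-|P_tr|^2=g(2-g)\frac{(z_t'r)^2}{|z_t|^2}\ge g\frac{(z_t'r)^2}{|z_t|^2}.
\end{equation}

We also use the following fact. Suppose that a finite family of random variables is partitioned into groups of size at least $k\ge1$. Suppose that the sum over each group, of size $k'$ say, satisfies $\E e^{\mathrm{sum}}\le C_1e^{ak'}$, where $C_1\ge1$. Then the average $\bar\xi$ of the whole family satisfies
\begin{equation}\label{e:jensen}
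\E e^{k\bar\xi}\le C_1e^{ak}.
\end{equation}
Indeed, concavity of $x\mapsto x^{k/k'}$ gives \eqref{e:jensen} for each group average, and $\bar\xi$ is a convex combination of these averages.

\subsection{Auxiliary lemmas for the bias analysis}
\begin{lemma}\label{l:ar}
Let $x_{t+1}-\mu=\Lambda(x_t-\mu)+\nu_{t+1}$, where $\Lambda=\mathrm{diag}(\rho_1,\ldots,\rho_K)$ and $|\rho_j|\le1$. Put $\lambda=1-\max_j|\rho_j|$ and $d_j^2=\min(T,1/(1-|\rho_j|))$. Suppose that $\E[\nu_{t+1}\mid\F_t]=0$, $\E[\nu_{t+1}\nu_{t+1}'\mid\F_t]\succeq c_1I$, $\E[|\nu_{t+1}|^8\mid\F_t]\le C_1$, and $\E|X_1|^8\le C_1$. Then Assumption \ref{a:x} holds with $L=1$ and with $A$ depending only on $(K,c_1,C_1)$.
\end{lemma}

Lemmas \ref{l:occ}--\ref{l:block} are stated under Assumptions \ref{a:u}--\ref{a:x}.

\begin{lemma}\label{l:occ}
For each $f\in(0,1)$ there is $R_f\ge1$ with the following property. If $\mathcal I\subset\{1,\ldots,T\}$ is an arithmetic progression with step $\ell\le4L\tau$ and $\ell|\mathcal I|\ge T/4$, then
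\[
\Pr\bigl(\#\{t\in\mathcal I:|X_t|>R_f\}>f|\mathcal I|\bigr)\le Ce^{-\kappa\lambda T}.
\]
Here $R_f$, $C$, and $\kappa$ depend only on $(f,A,K,L)$.
\end{lemma}

\begin{lemma}\label{l:spread}
Consider the slabs $\{X:|v'X-a|\le\rho\}$, $|v|=1$, that contain at least $(1-p)n$ of $X_1,\ldots,X_n$. Let $\omega$ be the infimum of their half-widths $\rho$, capped at one. For every integer $\ell\ge L$,
\[
\Pr(\omega<\varepsilon_\ell/2)\le Ce^{-\kappa T/\ell}.
\]
Moreover, $\Pr(\omega<1/(2A))\le Ce^{-\kappa\lambda T}$ and $\E[\omega^{-24}\one\{\omega\ge\varepsilon_L/2\}]\le C$.
\end{lemma}

\begin{lemma}\label{l:first}
$\|s_j^{-1}\|_2\le Cd_j^{-1}$ and $\|s_j^{-1}(\vartheta_{T+1}-\vartheta)\|_2\le Cd_j^{-1}T^{-1/2}$.
\end{lemma}

\begin{lemma}\label{l:block}
Let $\ell_0:=\min(1/g,\tau)$, $\ell:=2L\lceil\ell_0\rceil$, and $1\le t\le T-\ell$. Suppose that $z_s=Q(1,X_s')'$ for $s>t$, where the invertible matrix $Q$ is $\F_t$-measurable. For each $R\ge1$ there is $c>0$, depending only on $(R,A,K,L)$, such that for every $\F_t$-measurable $r$,
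\[
\E\bigl[|P_{t+\ell}\cdots P_{t+1}r|^2\mid\F_t\bigr]\le e^{-c\ell\min(g,\lambda)}|r|^2
\]
on the event $\{\max(|X_t|,\|Q\|,\|Q^{-1}\|)\le R\}$.
\end{lemma}

\begin{proof}[\bf Proof of Lemma \ref{l:ar}]
Here constants depend on $(K,c_1,C_1)$. Write $X_{t+\ell}=\Lambda^\ell X_t+M$, where $M:=\sum_{k<\ell}D^{-1}\Lambda^k\nu_{t+\ell-k}$. For an $\F_t$-measurable unit vector $v$, put
\[
\sigma^2:=\sum_{k<\ell}|D^{-1}\Lambda^kv|^2=\sum_jv_j^2d_j^{-2}\sum_{k<\ell}\rho_j^{2k}.
\]
The inner sum lies between $c\min(\ell,d_j^2)$ and $d_j^2$, and $d_j^2\le\tau$. Hence $c\min(1,\ell/\tau)\le\sigma^2\le1$. Orthogonality gives $\E[(v'M)^2\mid\F_t]\ge c\sigma^2$. The Burkholder and Minkowski inequalities give $\E[(v'M)^8\mid\F_t]\le C\sigma^8$. Since $\|\Lambda^\ell\|\le e^{-\lambda\ell}$, part i) follows.

The variable $Y:=v'X_{t+\ell}-a$ is $v'M$ plus an $\F_t$-measurable term. Thus $\E[Y^2\mid\F_t]\ge c\sigma^2$ and $\E[Y^4\mid\F_t]\le C(\E[Y^2\mid\F_t])^2$. The Paley--Zygmund inequality for $Y^2$ gives part ii).
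\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{l:occ}]
We may assume that $\lambda T$ is large, so that $\tau=1/\lambda$. Let $h$ be the smallest multiple of $\ell$ with $Ae^{-\lambda h/A}\le1/4$. Then $h\le C\tau$. Choose $\delta>0$ with $1+\delta A=2^{f/2}$, and put $R_f:=(6/\delta)^{1/8}$ and $V_t:=1+\delta|X_t|^8$. By Assumption \ref{a:x} i),
\[
\E[V_{t+h}\mid\F_t]\le1+\delta A+\tfrac14(V_t-1)\le2^{f/2}\,2^{-\one\{|X_t|>R_f\}}V_t .
\]
For the last step when $|X_t|>R_f$, use $V_t-1\ge6$ and $2+x/4\le(1+x)/2$ for $x\ge6$.

Take $k'$ dates with step $h$, and let $J$ count those with $|X_t|>R_f$. Iterate the last display, bound the contribution of the final date by a factor of two, and use $V_t\ge1$ and $\E V_t\le C$. This gives $\E2^J\le C2^{fk'/2}$.

The set $\mathcal I$ splits into such progressions, each of size at least $k:=\lfloor\ell|\mathcal I|/h\rfloor\ge c\lambda T$. By \eqref{e:jensen} and Markov's inequality, the probability in the lemma is at most $C2^{-fk/2}$.
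\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{l:spread}]
We may assume that $\ell\le n/2$. Fix a nonrandom pair $(v,a)$, and call $t$ a success if $|v'X_t-a|\ge\varepsilon_\ell$. The dates $\ell+1,\ldots,n$ split into progressions with step $\ell$, each of size at least $k:=\lfloor n/\ell\rfloor-1\ge T/(9\ell)$. Along a progression of size $k'$, Assumption \ref{a:x} ii) gives
\[
\E e^{-\#\text{successes}}\le\bigl(1-(1-e^{-1})/A\bigr)^{k'}\le e^{-0.6k'/A}.
\]
By \eqref{e:jensen}, the fraction of successes among these dates is below $1/(2A)$ with probability at most $e^{-0.1k/A}$. Since $n-\ell\ge n/2$,
\begin{equation}\label{e:fixed}
\Pr(\text{fewer than }2pn\text{ successes among }t\le n)\le e^{-\kappa T/\ell}.
\end{equation}

Let $M\ge1$. By Markov's inequality, outside an event of probability $C/M$, at most $pn/2$ of the points have $|X_t|>M$. If in addition $\omega<\varepsilon_\ell/2$, there is a pair $(v,a)$ for which at least $(1-3p/2)n$ points satisfy both $|X_t|\le M$ and $|v'X_t-a|<\varepsilon_\ell/2$. In particular, $|a|\le M+1$.

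Take an $\varepsilon_\ell/(4M)$-net of the unit sphere and an $\varepsilon_\ell/4$-net of $[-M-1,M+1]$, with at most $(CM/\varepsilon_\ell)^{K+1}$ pairs in total. At the nearest pair in the net, none of these points is a success, so there are fewer than $2pn$ successes. By \eqref{e:fixed},
\[
\Pr(\omega<\varepsilon_\ell/2)\le C/M+(CM/\varepsilon_\ell)^{K+1}e^{-\kappa T/\ell}.
\]
Now use $\varepsilon_\ell^{-2}\le A^2T/\ell$ and choose $M=\exp(\kappa T/(2(K+1)\ell))$. This proves the first claim, with a smaller $\kappa$.

The second claim is the case $\ell=L\lceil\tau\rceil$. For the third, put $\ell_i:=2^iL$ and split the range of $\omega$ at the points $\varepsilon_{\ell_i}/2$. The expectation is at most
\[
(2A)^{24}+C\sum_{i\ge0:\,\ell_i<\tau}(T/\ell_i)^{12}e^{-\kappa T/(2\ell_i)}\le C.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{l:first}]
Bars denote averages over $t\le n$. Put $H:=(1+\overline{|X|^2})^{1/2}$ and $U:=|\bar u|+|\overline{Xu}|$. Then $\|H\|_8\le C$, and the Burkholder and Minkowski inequalities give $\|U\|_8\le CT^{-1/2}$.

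We first record deterministic bounds. By the definition of $\omega$, and since $s_k\ge1$,
\begin{equation}\label{e:slow}
s_k/d_k\ge\max(\omega,1/T).
\end{equation}
If $R\ge1$ and at least $(1-p)n$ points have $|X_t|\le R$, then
\begin{equation}\label{e:sup}
s_k/d_k\le R,\qquad|m_k-\mu_k|/d_k\le2R.
\end{equation}
Indeed, the interval in Step 1 is no longer than $[\mu_k-d_kR,\mu_k+d_kR]$, and the two intersect because each contains more than half of the points. By Chebyshev's inequality, \eqref{e:sup} always holds with $R=H/\sqrt p$. Finally, every slab of half-width less than $\omega$ misses more than $pn$ points. The sample covariance matrix $\widehat\Sigma$ of $X_1,\ldots,X_n$ therefore satisfies $\widehat\Sigma\succeq p\omega^2I$.

Let $\Delta:=D(\widetilde\beta-\beta)$, so that $|\Delta|\le CT$. The first entry of $\vartheta_{T+1}-\vartheta$ is $\bar u+(m-\bar x)'D^{-1}\Delta$, and the others are $SD^{-1}\Delta$. Hence $|\vartheta_{T+1}-\vartheta|\le U+CH|\Delta|$.

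If $\omega>0$, the value of $\Delta$ before clipping is $\widehat\Sigma^{-1}(\overline{Xu}-\bar X\bar u)$. Clipping does not increase the error in any entry, so $|\Delta|\le C\omega^{-2}HU$. With $\mathcal E:=\{\omega\ge\varepsilon_L/2\}$, we obtain
\[
(d_j/s_j)|\vartheta_{T+1}-\vartheta|\le C\omega^{-3}H^2U\,\one_{\mathcal E}+CT^2(U+H)\,\one_{\mathcal E^c}.
\]
By H\"older's inequality and Lemma \ref{l:spread}, the $L^2$ norm of the right side is at most
\[
C\|\omega^{-3}\one_{\mathcal E}\|_8\|H\|_8^2\|U\|_8+CT^2\Pr(\mathcal E^c)^{1/4}\le CT^{-1/2}.
\]
Similarly, $d_j/s_j\le\omega^{-1}\one_{\mathcal E}+T\one_{\mathcal E^c}$ has bounded $L^2$ norm.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{l:block}]
Put $r_t:=r$, $r_s:=P_sr_{s-1}$, $\widehat z_s:=z_s/|z_s|$, and $\xi_s:=\widehat z_s'r_{s-1}$. Sums run over $t<s\le t+\ell$. Since $r=r_{s-1}+g\sum_{t<s'<s}\xi_{s'}\widehat z_{s'}$, we have $|\widehat z_s'r|\le|\xi_s|+g\sum_{s'}|\xi_{s'}|$. Therefore $\sum_s(\widehat z_s'r)^2\le(1+g\ell)^2\sum_s\xi_s^2$. As $g\ell\le4L$, \eqref{e:energy} gives
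\begin{equation}\label{e:decr}
|r|^2-|r_{t+\ell}|^2\ge g\sum_s\xi_s^2\ge\frac g{(1+4L)^2}\sum_s(\widehat z_s'r)^2 .
\end{equation}

Work on the event in the lemma, with $r\neq0$, and fix $s$ with $\ell/2<s-t\le\ell$. Write $Q'r=(a,v')'$. Then $z_s'r=a+v'X_s$ and $a^2+|v|^2\ge|r|^2/R^2$. By Assumption \ref{a:x} i), there is a constant $M\ge1$ with $\Pr(|X_s|>M\mid\F_t)\le1/(2A)$. When $|X_s|\le M$, we have $|z_s|\le R(1+M)$.

If $M|v|\le|a|/2$, then $|z_s'r|\ge|a|/2\ge c|r|$ whenever $|X_s|\le M$. Otherwise $|v|\ge c|r|$. Then, by Assumption \ref{a:x} ii), both $|X_s|\le M$ and $|z_s'r|\ge|v|\varepsilon_{s-t}$ hold with conditional probability at least $1/(2A)$. Since $\varepsilon_{s-t}^2\ge A^{-2}\ell_0/\tau$ and $\ell_0\le\tau$, both cases give
\[
\E[(\widehat z_s'r)^2\mid\F_t]\ge c|r|^2\ell_0/\tau .
\]
Insert these $\ell/2$ bounds into \eqref{e:decr}, and note that $g\ell_0/\tau=\min(g,1/\tau)\ge\min(g,\lambda)$.
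\end{proof}

\subsection{Bias of the corrected estimator}
\begin{proof}[\bf Proof of Proposition \ref{p:bias}]
By \eqref{e:energy} and $|z_t|\ge1$, we have $|r_T|\le1$ and
\[
\sum_{t>n}w_t^2\le g\sum_{t>n}(|r_{t-1}|^2-|r_t|^2)\le g .
\]
The variable $s_j^{-1}w_t$ is bounded and $\F_t$-measurable. The last term of \eqref{e:decomp} therefore has mean zero and second moment at most $Cg\,\E s_j^{-2}$. Lemma \ref{l:first} now gives part b). By the Cauchy--Schwarz inequality and the same lemma, part a) follows from
\begin{equation}\label{e:contract}
\E|r_T|^2\le C\exp(-\kappa\min(g,\lambda)T).
\end{equation}

To prove \eqref{e:contract}, we may assume that $\lambda T$ is large. We have $z_t=Q(1,X_t')'$, with the $\F_n$-measurable matrix
\[
Q=\begin{pmatrix}1&0\\S^{-1}(\mu-m)&S^{-1}D\end{pmatrix}.
\]
Let $\mathcal G\in\F_n$ be the event that $\omega\ge1/(2A)$ and at least $(1-p)n$ of $X_1,\ldots,X_n$ have norm at most $R_p$. Lemmas \ref{l:occ} and \ref{l:spread} give $\Pr(\mathcal G^c)\le Ce^{-\kappa\lambda T}$. On $\mathcal G$, the bounds \eqref{e:slow} and \eqref{e:sup} give $\|Q\|,\|Q^{-1}\|\le C$.

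Take $\ell\le4L\tau$ from Lemma \ref{l:block}. Put $t_k:=n+k\ell$ and $J:=\lfloor(T-n)/\ell\rfloor$. Then $J\ell\ge T/4$, because $T/\tau$ is large. Let $Z_k$ count the indices $0\le k'<k$ with $|X_{t_{k'}}|\le R_{1/2}$. By Lemma \ref{l:block} and $\|P_t\|\le1$, the sequence
\[
\one_{\mathcal G}\,|r_{t_k}|^2\exp(c\ell\min(g,\lambda)Z_k),\qquad k=0,\ldots,J,
\]
is a supermartingale that starts at a value of at most one. Consequently,
\[
\E|r_T|^2\le\exp(-c\ell\min(g,\lambda)J/2)+\Pr(\mathcal G^c)+\Pr(Z_J<J/2).
\]
Lemma \ref{l:occ} bounds the last term by $Ce^{-\kappa\lambda T}$. This proves \eqref{e:contract}.
\end{proof}

\subsection{Observationally equivalent structures}
\begin{proof}[\bf Proof of Proposition \ref{p:lower}]
Let $\delta:=1/(2T)$ and $\alpha:=1-\delta$, so that $\alpha^T\ge1/2$.

\textit{Two types of units.} A unit of type 0 has $\mu=\eta=\beta=0$ and independent errors $u_t\sim\cN(0,\alpha^{t-1})$. A unit of type 1 has $\mu\sim\cN(0,1/\delta)$, $\eta=\delta\mu$, $\beta=-\delta$, and independent errors $u_t\sim\cN(0,\alpha^t)$ that are also independent of $\mu$. For both types, $y_t=\beta(x_t-\mu)+u_t$. Given $B=(B_1,\ldots,B_{T-1})\in\{0,1\}^{T-1}$, independent of $(\mu,u)$, set
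\begin{equation}\label{e:reset}
x_1=0,\qquad x_{t+1}-\mu=(1+\beta)B_t(x_t-\mu)+u_t .
\end{equation}
We call $B_t=0$ a reset. If $B_t=1$, then $x_{t+1}=x_t+y_t$.

\textit{Without resets, the two types generate the same data.} Let $y_t\sim\cN(0,\alpha^{t-1})$, $t\ge1$, be an infinite independent sequence, and put $x_t:=\sum_{s<t}y_s$. For $t\le T$ these are the data of type 0. Now define
\[
\mu:=\sum_{s\ge1}y_s,\qquad u_t:=y_t-\delta(\mu-x_t)=y_t-\delta\sum_{s\ge t}y_s .
\]
The tail sum $\sum_{s\ge t}y_s$ has variance $\alpha^{t-1}/\delta$. Hence $\mu\sim\cN(0,1/\delta)$, and $u_t$ is uncorrelated with this tail sum and with $y_1,\ldots,y_{t-1}$. By joint normality, $u_t$ is independent of $(\mu,u_1,\ldots,u_{t-1})$. Its variance is $\mathrm{cov}(u_t,y_t)=\alpha^t$. The same data are thus generated by type 1.

\textit{The two structures.} Let $\cB$ be the law under which the $B_t$ are independent with $\Pr(B_t=0)=\lambda/4$. It gives mass $q:=(1-\lambda/4)^{T-1}\ge e^{-\lambda T}$ to the sequence without resets. Let $\cB_\pm$ be obtained by adding $\pm q/2$ to this mass and dividing the whole measure by $1\pm q/2$. Put $\zeta:=(\tau/T)^4/2\ge e^{-4\lambda T}/2$. The structure $\mathbb P_\pm$ has three groups of units:
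\begin{enumerate}[a)]
\item type 1 with $B\sim\cB_\pm$, with probability $\zeta(1\pm q/2)$;
\item type 0 with $B\sim\cB_\mp$, with probability $\zeta(1\mp q/2)$;
\item type 0 with $B\sim\cB$, with probability $1-2\zeta$.
\end{enumerate}
Let $\F_t$ be generated by the group, $\mu$, and $(u_s,B_s)_{s<t}$.

Passing from $\mathbb P_-$ to $\mathbb P_+$ only moves a mass $\zeta q$ of units without resets from type 0 to type 1. The two structures are therefore observationally equivalent. Their average slopes differ by $\zeta q\delta\ge(4T)^{-1}e^{-5\lambda T}$.

\textit{Verification of the assumptions.} Assumption \ref{a:u} is immediate. With $X_t=(x_t-\mu)/\sqrt\tau$,
\[
\E X_1^8\le\tfrac32\zeta\cdot105\,(2T/\tau)^4=1260 .
\]
The probability of a reset at $t$ given $\F_t$ is $\lambda/4$ in group c) and after any earlier reset. Otherwise it is
\[
\frac\lambda4\cdot\frac{(1-\lambda/4)^{t-1}}{(1-\lambda/4)^{t-1}\pm q/2}.
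\]
It thus always lies in $[\lambda/6,\lambda/2]$.

Let $Y\in\{1,\ldots,\ell\}$ be one plus the length of the final run of ones in $B_{t+1},\ldots,B_{t+\ell-1}$. By \eqref{e:reset}, given $\F_t$ and $B$, the variable $X_{t+\ell}$ is normal. Its mean is $(1+\beta)^\ell B_t\cdots B_{t+\ell-1}X_t$, and its variance lies between $Y/(8\tau)$ and $Y/\tau$. The bounds on the reset probability give
\[
\E[B_t\cdots B_{t+\ell-1}\mid\F_t]\le e^{-\lambda\ell/6},\qquad\Pr(Y>k\mid\F_t)\le e^{-\lambda k/6}.
\]
As $Y\le T$, it follows that $\E[Y^4\mid\F_t]\le C\tau^4$ for an absolute constant $C$. This proves Assumption \ref{a:x} i) for $A\ge A_0$.

Finally,
\[
\Pr(Y\ge\min(\ell,\tau)\mid\F_t)\ge(1-\lambda/2)^{\lceil\tau\rceil-1}\ge1-\lambda\tau/2\ge1/2 .
\]
A normal variable lies at least half a standard deviation from any given point with probability above $1/2$. Hence $|X_{t+\ell}-a|\ge\frac16\min(1,\sqrt{\ell/\tau})$ with conditional probability at least $1/4$. This proves Assumption \ref{a:x} ii).
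\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{c:width}]
The lower bound is Proposition \ref{p:lower}. The mean of $\widehat\beta$ is the same under observationally equivalent structures, so \eqref{e:scalar} gives the upper bound. Along the drifting sequences, $\lambda T$ is bounded if $\gamma\ge1$, and $\lambda T\asymp T^{1-\gamma}$ if $\gamma<1$.
\end{proof}

\subsection{Risk and asymptotic distribution}
\begin{proof}[\bf Proof of Proposition \ref{p:risk}]
The upper bound follows from \eqref{e:scalar}, Proposition \ref{p:bias} b), and independence across units. Under one of the two structures in Proposition \ref{p:lower}, any estimator has a root mean squared error of at least half the difference in average slopes. This gives the second term of the lower bound.

For the first term, generate $(x,u)$ as in group c) above. Put $y_t=\beta x_t+u_t$, where $\beta$ is an independent, $\F_1$-measurable Bernoulli variable with mean $1/2\pm1/(4\sqrt N)$. Both structures lie in $\cP_\lambda$. The Kullback--Leibler divergence between the two samples is at most that between the two samples of slopes, which is bounded by an absolute constant. The two-point bound \citep[Theorem 2.2]{Tsy09} then gives a root mean squared error of at least a constant multiple of the difference in means, $1/(2\sqrt N)$.
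\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:clt}]
Put $\xi_i:=\widehat\beta_{i,j}-\beta_{i,j}$. In both cases $(\log N)/T\to0$, so $g\to0$, and Proposition \ref{p:bias} b) gives $\E\xi_i^2\to0$. In the first case $\min(g,\lambda)T/\log N\to\infty$, so part a) gives $\sqrt N\,\E\xi_i\to0$. In the second case $\min(g,\lambda)T\ge\min(\sqrt{T\log N},\lambda T)$. If the minimum is $\lambda T$, the bias is $O(1/T)$, as in \eqref{e:scalar}. Otherwise it is at most $Ce^{-\kappa\sqrt{T\log N}}=o(N^{-1/2})$. So again $\sqrt N\,\E\xi_i\to0$.

Thus $N^{-1/2}\sum_i\xi_i\to0$ in $L^2$, which is the first claim. The slopes are bounded, so Lyapunov's central limit theorem applies to them, and their sample variance is consistent. Finally, $\widehat\sigma_j$ differs from their sample standard deviation by at most $(N^{-1}\sum_i\xi_i^2)^{1/2}=o_P(1)$.
\end{proof}

\subsection{The distribution of the slopes}
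\begin{proof}[\bf Proof of Proposition \ref{p:dist}]
In parts a) and b) we may assume that $T$ is large.

\textit{Part a).} Use the whole panel, with $z_t:=(1,x_t')'$ and $g=1$. Put $\theta:=(\eta,\beta')'$ and $b:=e_j'\theta=\beta_j$. For $0\le s<t\le T$, define
\[
r_{s,s}:=e_j,\qquad r_{s,t}:=P_tr_{s,t-1},\qquad w_{s,t}:=z_t'r_{s,t-1}/|z_t|^2,
\]
and let $r_{T,T}:=e_j$. Since $r_{s,t-1}-r_{s,t}=w_{s,t}z_t$, for every $s$ we have
\begin{equation}\label{e:tele}
b=\sum_{t>s}w_{s,t}(y_t-u_t)+r_{s,T}'\theta .
\end{equation}
For a chain $\mathbf t$ of dates $0=t_0<t_1<\cdots<t_k\le T$, put $\Pi(\mathbf t):=\prod_{l=1}^kw_{t_{l-1},t_l}y_{t_l}$, with an empty product equal to one. Summing over all chains of length $k$, define
\[
\Psi_k:=\sum_{\mathbf t}\Pi(\mathbf t),\qquad\Gamma_k:=\sum_{\mathbf t}\Pi(\mathbf t)\,r_{t_k,T}'\theta .
\]
The statistic $\Psi_k$ is a function of the data alone, and $\Psi_0=1$. Applying \eqref{e:tele} with $s=t_k$ to each chain gives
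\[
b\Psi_k-\Psi_{k+1}=\Gamma_k-\sum_{\mathbf t}\sum_{t>t_k}\Pi(\mathbf t)\,w_{t_k,t}\,u_t .
\]
The variables $b$, $\Pi(\mathbf t)$, and $w_{t_k,t}$ are $\F_t$-measurable for $t>t_k$. The double sum therefore has mean zero, also after multiplication by a power of $b$; integrability follows from the bounds below. Telescoping yields
\begin{equation}\label{e:mom}
\E b^k-\E\Psi_k=\sum_{i=0}^{k-1}\E[b^{k-1-i}\Gamma_i].
\end{equation}

Fix a chain of length $i$. Since $|z_t|\ge1$, we have $|w_{s,t}y_t|\le|r_{s,t-1}|(|\theta|+|u_t|)$. Also, $|\theta|\le C$, and successive conditioning gives $\E\prod_{l=1}^i(|\theta|+|u_{t_l}|)^2\le C^i$. For each date $t$, let $t_l$ be the last chain date with $t_l\le t$, and define
\[
\varrho_t:=|r_{t_l,t}|\prod_{l'=1}^l|r_{t_{l'-1},t_{l'}-1}| .
\]
This process is adapted, nonincreasing, and bounded by one. By the Cauchy--Schwarz inequality,
\[
\E|\Pi(\mathbf t)\,r_{t_i,T}'\theta|\le C^{i+1}\|\varrho_T\|_2 .
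\]

Cut the dates after period 1 into $J:=\lfloor(T-1)/(2L)\rfloor$ consecutive sub-panels $(t,t+2L]$. At most $i$ of them contain a chain date. On each of the others, Lemma \ref{l:block} applies with $\ell=2L$ and $Q=\bigl(\begin{smallmatrix}1&0\\\mu&I\end{smallmatrix}\bigr)$. It gives $\E[\varrho_{t+2L}^2\mid\F_t]\le e^{-c}\varrho_t^2$ when $|X_t|\le R_{1/2}$. By Lemma \ref{l:occ}, this condition holds at half or more of the $J$ starting dates, except with probability $Ce^{-\kappa T}$. The supermartingale argument used for \eqref{e:contract} then gives
\[
\E\varrho_T^2\le e^{-c(J/2-i)}+Ce^{-\kappa T}\le C^{i+1}e^{-\kappa T}.
\]
There are $\binom Ti$ chains of length $i$. Hence \eqref{e:mom} implies, for some $\kappa_1>0$ and all $1\le k\le T$,
\[
|\E b^k-\E\Psi_k|\le C^ke^{-\kappa_1T}\sum_{i<k}\binom Ti\le(CeT/k)^ke^{-\kappa_1T}.
\]
If $k\le\kappa T$ and $\kappa\le\kappa_1/2$ is small enough, then $(CeT/k)^k\le e^{\kappa_1T/2}$. Since $\E\Psi_k$ is the same under both structures, part a) follows.

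\textit{Part b).} Let $\varphi_F$ and $\varphi_G$ be the characteristic functions. Esseen's smoothing inequality \citep[Section XVI.3]{Fel71} states that, if $G$ has a density bounded by $A$, then for every $U>0$,
\[
\sup_b|F(b)-G(b)|\le\frac1\pi\int_{-U}^U\frac{|\varphi_F(s)-\varphi_G(s)|}{|s|}\,ds+\frac{24A}{\pi U}.
\]
Take $\kappa$ from part a), $k:=\lfloor\kappa T\rfloor$, and $U:=k/(e^2A)$. Both laws are supported on $[-A,A]$. A Taylor expansion of order $k$ bounds the integrand by
\[
Ce^{-\kappa T}e^U+2A\,(AU)^k/k!\le Ce^{-\kappa T/2}+2Ae^{-k}.
\]
The integral is therefore exponentially small, and the last term is at most $C/T$.

\textit{Part c).} Let the $x_t$ be independent random signs, independent of $\beta\in[-1/2,1/2]$, and let $\eta=\mu=0$. Given $\beta$ and all regressors, let the $y_t\in\{-1,1\}$ be independent with means $\beta x_t$. This structure lies in $\cP^*$, and the regressors are strictly exogenous. A data sequence has probability $4^{-T}\E\prod_t(1+\beta x_ty_t)$, which depends only on the first $T$ moments of $\beta$.

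Put $M:=T+3$ and $\beta=\frac12\cos\phi$, where $\phi\in[0,\pi]$ has one of the two densities
\[
\frac2\pi\sin^2\phi\,(1\pm\cos M\phi).
\]
For $k\le T$, the function $\sin^2\phi\cos^k\phi$ is a cosine polynomial of degree less than $M$, so it is orthogonal to $\cos M\phi$. The two laws of $\beta$ thus share their first $T$ moments. Their densities are at most $8/\pi$.

Choose an interval of length $\pi/M$ that contains $\pi/2$ and on which $\cos M\phi$ does not change sign. On it, $\sin^2\phi\ge1/2$, because $M\ge5$. The two probabilities of this interval differ by at least $(4/\pi)(1/2)(2/M)$. Hence $\sup_b|F(b)-G(b)|\ge2/(\pi M)\ge c/T$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem[Alvarez and Arellano(2022)]{AA22} Alvarez, J., and M. Arellano (2022): ``Robust likelihood estimation of dynamic panel data models,'' \emph{Journal of Econometrics}, 226, 21--61.
\bibitem[Beyhum et al.(2026)]{BDPW26} Beyhum, J., G. Dhaene, C. Pakel, and M. Weidner (2026): ``Approximate operator inversion for average effects in nonlinear panel models,'' arXiv:2605.05037.
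\bibitem[Bonhomme(2025)]{Bon25} Bonhomme, S. (2025): ``Back to feedback: Dynamics and heterogeneity in panel data,'' arXiv:2512.17576.
\bibitem[Chamberlain(2022)]{Cham22} Chamberlain, G. (2022): ``Feedback in panel data models,'' \emph{Journal of Econometrics}, 226, 4--20.
\bibitem[Chernozhukov et al.(2013)]{CFHN13} Chernozhukov, V., I. Fern\'andez-Val, J. Hahn, and W. Newey (2013): ``Average and quantile effects in nonseparable panel models,'' \emph{Econometrica}, 81, 535--580.
\bibitem[Chudik and Pesaran(2015)]{CP15} Chudik, A., and M. H. Pesaran (2015): ``Common correlated effects estimation of heterogeneous dynamic panel data models with weakly exogenous regressors,'' \emph{Journal of Econometrics}, 188, 393--420.
\bibitem[Deshpande et al.(2018)]{DMST18} Deshpande, Y., L. Mackey, V. Syrgkanis, and M. Taddy (2018): ``Accurate inference for adaptive linear models,'' \emph{International Conference on Machine Learning}; extended version, arXiv:1712.06695.
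\bibitem[Dhaene and Jochmans(2015)]{DJ15} Dhaene, G., and K. Jochmans (2015): ``Split-panel jackknife estimation of fixed-effect models,'' \emph{Review of Economic Studies}, 82, 991--1030.
\bibitem[Dhaene and Juodis(2026)]{DJu26} Dhaene, G., and A. Juodis (2026): ``Almost uniform bias correction for persistent panel local projections,'' arXiv preprint, October.
\bibitem[Feller(1971)]{Fel71} Feller, W. (1971): \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed., Wiley.
\bibitem[Fern\'andez-Val and Lee(2013)]{FL13} Fern\'andez-Val, I., and J. Lee (2013): ``Panel data models with nonadditive unobserved heterogeneity: Estimation and inference,'' \emph{Quantitative Economics}, 4, 453--481.
\bibitem[Guo(1994)]{Guo94} Guo, L. (1994): ``Stability of recursive stochastic tracking algorithms,'' \emph{SIAM Journal on Control and Optimization}, 32, 1195--1225.
\bibitem[Hsiao et al.(1999)]{HPT99} Hsiao, C., M. H. Pesaran, and A. K. Tahmiscioglu (1999): ``Bayes estimation of short-run coefficients in dynamic panel data models,'' in \emph{Analysis of Panels and Limited Dependent Variable Models}, Cambridge University Press.
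\bibitem[Lee(2026)]{Lee26} Lee, W. (2026): ``Identification and estimation of dynamic random coefficient models,'' arXiv:2505.01600.
\bibitem[Okui and Yanagi(2019)]{OY19} Okui, R., and T. Yanagi (2019): ``Panel data analysis with heterogeneous dynamics,'' \emph{Journal of Econometrics}, 212, 451--475.
\bibitem[Pesaran and Smith(1995)]{PS95} Pesaran, M. H., and R. Smith (1995): ``Estimating long-run relationships from dynamic heterogeneous panels,'' \emph{Journal of Econometrics}, 68, 79--113.
\bibitem[Tang and Yu(2026)]{TY26} Tang, X., and P. Yu (2026): ``Estimation of random-coefficient dynamic panel data models with a fixed $T$,'' arXiv:2608.23988.
\bibitem[Tian et al.(2017)]{TKV17} Tian, K., W. Kong, and G. Valiant (2017): ``Learning populations of parameters,'' \emph{Advances in Neural Information Processing Systems}, 30.
\bibitem[Tsybakov(2009)]{Tsy09} Tsybakov, A. B. (2009): \emph{Introduction to Nonparametric Estimation}, Springer.
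\end{thebibliography}
\end{document}
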